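# The Heintze–Karcher and Lévy–Gromov inequalities without non-branching assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Heintze–Karcher inequality in every CD(K,N) space with 1<N<∞, and more generally under CD\*(K,N). Geodesics may branch, and the set need not have any boundary regularity. The proof constructs a canonical mean curvature for the level sets of a distance function, together with a decomposition of the measure into possibly overlapping CD(K,N) needles. As an application, we remove the essential non-branching hypothesis from the Lévy–Gromov–Milman isoperimetric inequality.

## 1. Introduction

### 1.1 Previous results

The Heintze–Karcher inequality [HK] bounds the volume of a tube in terms of the mean curvature of its base. Ketterer [K1, Theorem 1.1] proved it for a set Ω in a CD(K,N) space under the following hypotheses:

- the space is essentially non-branching and has finite measure;
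- ∂Ω is a null set with *finite outer curvature*, meaning that almost every transport ray of the signed distance that meets the exterior of Ω crosses ∂Ω.

His proof uses the needle decomposition of Cavalletti and Mondino [CM], which extends that of Klartag [Kl]. The same decomposition gives the Lévy–Gromov–Milman inequality in essentially non-branching spaces [CM].

Later work includes inradius bounds in essentially non-branching MCP spaces [BKMW]. In RCD spaces there are rigidity theorems [K2], Laplacian and Heintze–Karcher bounds for perimeter minimizers and isoperimetric sets [MS, APPS], and Willmore inequalities [GV]. RCD spaces are also essentially non-branching.

Cavalletti and Milman [CMi] allow overlapping needles in their condition CD¹, but derive it from CD only under essential non-branching. Without that hypothesis, a sharp isoperimetric inequality is known for CD(0,N) spaces with Euclidean volume growth [BK]. To my knowledge, none of the three theorems below was known in general CD(K,N) spaces.

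### 1.2 Setting

Throughout, $(X,d,m)$ is a complete separable CD\*(K,N) space with $\operatorname{supp}m=X$, $K\in\mathbb R$ and $1<N<\infty$. The condition CD(K,N) implies CD\*(K,N). The space $X$ is proper and geodesic, and it is compact if $K>0$ [BS].

Put $n=N-1$ and $\kappa=K/n$. Let $\sin_\kappa,\cos_\kappa$ solve $y''+\kappa y=0$ with initial data $(0,1)$ and $(1,0)$. Let $\pi_\kappa=\pi/\sqrt\kappa$ if $\kappa>0$, and $\pi_\kappa=\infty$ otherwise. For $H\in(-\infty,\infty]$ and $r>0$, set
$$J_H(r)=\Big(\cos_\kappa r+\frac Hn\sin_\kappa r\Big)_+^n\,1_{r<\pi_\kappa},\qquad j_H(R)=\int_0^RJ_H(r)\,dr .$$

Let $\Omega\subsetneq X$ be nonempty and closed. Write $u=d_\Omega=d(\cdot,\Omega)$, $U=\{u>0\}$ and $U_R=\{0<u<R\}$. Our only further assumption is that $m(U_R)<\infty$ for all $R$. This is automatic if $m(X)<\infty$ or if $\partial\Omega$ is compact. Put
$$\Gamma_\varepsilon=\{(x,y)\in U\times U:\ u(y)-u(x)=d(x,y)=\varepsilon\}.$$

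An **ε-contraction** is a measure on $\Gamma_\varepsilon$ whose second marginal is $m|_{\{u>\varepsilon\}}$ and whose first marginal has the form $a\,m$. It moves mass a distance ε towards Ω along shortest paths. We call $a$ its *Jacobian*.

The contraction is **balanced** if, for every compact interval $I\subset(0,\infty)$, the integral $\int_{u^{-1}(I)}a^2\,dm$ is finite and minimal among ε-contractions. By strict convexity, all balanced ε-contractions have the same Jacobian, denoted $a_\varepsilon$.

A **needle** consists of:

- a unit-speed geodesic $\gamma:[0,\ell)\to X$, with $0<\ell\le\infty$ and $u(\gamma(t))=t$;
- a continuous $h:(0,\ell)\to(0,\infty)$ such that $f=h^{1/n}$ satisfies $f''+\kappa f\le0$ in distributions.

We set $h=0$ on $[\ell,\infty)$, and first derivatives are taken from the right. The limits $f(0)\in[0,\infty)$ and $f'(0)\in(-\infty,\infty]$ exist.

A **needle decomposition** is a measurable family of needles, indexed by a standard finite measure space $(Q,q)$, such that
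$$m|_U=\int_Q(\gamma_\alpha)_\#(h_\alpha\,dt)\,dq(\alpha).$$
The needles need not be disjoint.

### 1.3 Results

**Theorem 1 (mean curvature and needles).**

(a) Balanced ε-contractions exist for all ε in a full-measure subset $\mathcal E$ of some interval $(0,\varepsilon_0)$. The limit
$$\mathsf H=\lim_{\mathcal E\ni\varepsilon\to0}\frac{a_\varepsilon-1}{\varepsilon}$$
exists in measure on every $U_R$ and is finite almost everywhere.

(b) There is a needle decomposition with $h_\alpha'(t)/h_\alpha(t)=\mathsf H(\gamma_\alpha(t))$ for $q$-a.e. α and a.e. $t\in(0,\ell_\alpha)$.

We regard $\mathsf H$ as the mean curvature of the level sets of $u$. Its values on a collar $U_\delta$ depend only on $d,m,u$ in that collar.

Given any decomposition as in (b), let Σ be the image of $h_\alpha(0)\,dq(\alpha)$ under
$$\alpha\mapsto\big(\gamma_\alpha(0),\ nf_\alpha'(0)/f_\alpha(0)\big)\in\partial\Omega\times(-\infty,\infty].$$
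It records surface measure and mean curvature. The total solid angle at vertices is
$$\Theta=\int_{\{f_\alpha(0)=0\}}f_\alpha'(0)^n\,dq(\alpha).$$

**Theorem 2 (Heintze–Karcher).** For every $R>0$,
$$m(U_R)\ \le\ \int\!\!\int_0^RJ_H(r)\,dr\,d\Sigma(p,H)+\Theta\int_0^{\min(R,\pi_\kappa)}\sin_\kappa^nr\,dr. \tag{1}$$
The right side does not depend on the decomposition. It equals
$$\lim_{\delta\downarrow0}\frac1\delta\int_{U_\delta}j_{\mathsf H(x)}\big(R-u(x)\big)\,dm(x).\tag{2}$$
If it is finite for some $R$, then $(\mathrm{id},\mathsf H)_\#(\delta^{-1}m|_{U_\delta})\to\Sigma$ against $C_c(X\times\mathbb R)$. In that case Σ and Θ are themselves independent of the decomposition.

Under Ketterer's hypotheses, $\Theta=0$ and (1) gives his theorem (see §5).

For a Borel set $E$, let $m^+(E)=\liminf_{\varepsilon\downarrow0}\varepsilon^{-1}\big(m(\{d_E<\varepsilon\})-m(E)\big)$. Milman's sharp isoperimetric bound for weighted manifolds [Mi] is
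$$\mathcal I_{K,N,D}(v)=\inf_{H\in\mathbb R,\ 0\le r\le D}\max\Big\{\frac{v}{j_{-H}(r)},\frac{1-v}{j_H(D-r)}\Big\}.$$

**Theorem 3 (Lévy–Gromov–Milman).** Suppose $m(X)=1$ and $\operatorname{diam}X\le D<\infty$. Every Borel set $E$ with $0<m(E)<1$ satisfies
$$m^+(E)\ge\mathcal I_{K,N,D}(m(E)).$$
In particular, if $K>0$ then $m^+(E)\ge V'(V^{-1}(m(E)))$, where $V(\theta)=\int_0^\theta\sin_\kappa^n\big/\int_0^{\pi_\kappa}\sin^n_\kappa$.

**Examples.** Equality holds in (1) for a point in $\mathbb R^N$. It also holds for a convex polygon in the Euclidean plane, where $\Theta=2\pi$. Neither set has finite outer curvature.

For a branching example, take $\Omega=[-l_1,l_1]\times[-l_2,l_2]$ in the CD(0,2) space $(\mathbb R^2,\|\cdot\|_\infty,\mathcal L^2)$. A balanced contraction rescales each side of a level rectangle linearly. Hence $\mathsf H=1/(l_2+u)$ on vertical sides and $\mathsf H=1/(l_1+u)$ on horizontal sides, which is the crystalline curvature. Both sides of (1) equal $4(l_1+l_2)R+4R^2$.

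**Scope.** The right side of (1) can be infinite, as it is for a Euclidean cube. Theorem 1 concerns distance functions and does not assert the mean-zero form of localization. We do not treat equality cases.

### 1.4 The idea

When geodesics branch, we cannot choose the Wasserstein geodesic along which the curvature inequality holds. Balancing overcomes this. If the discrete Riccati inequality fails, balancing produces a set $W$ and two measures such that *every* Wasserstein midpoint of these measures is concentrated on $W$. The curvature inequality then gives $m(W)>m(W)$. This is Proposition 8.

Several ingredients are borrowed. Lemma 4 and the optimization of layer thicknesses in Proposition 8 follow ideas of [CS, CM]. The finite approximation in Lemma 5 is as in [CH]. Lemma 6 is a continuous form of the balanced allocations of [Fu, Ha]. Section 6 follows Gromov's scheme [Gr] of applying Heintze–Karcher to a minimizer.

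## 2. Preliminaries

**The curvature condition.** Let $\sigma^{(\tau)}(\theta)=\sin_{K/N}(\tau\theta)/\sin_{K/N}\theta$, with value τ at $\theta=0$ and value ∞ for $\theta\ge\pi_{K/N}$. For boundedly supported probabilities $\mu_i=\rho_im$, the condition CD\*(K,N) provides an optimal coupling ω and a $W_2$-geodesic $\mu_\tau=\rho_\tau m$ with
$$\int\rho_\tau^{1-1/N}dm\ge\int\big[\sigma^{(1-\tau)}(d(x,z))\rho_0(x)^{-1/N}+\sigma^{(\tau)}(d(x,z))\rho_1(z)^{-1/N}\big]d\omega .$$
If $\mu_i\le m/V_i$ and $\mu_\tau(W)=1$, Hölder's inequality gives
$$m(W)^{1/N}\ge\int\big[\sigma^{(1-\tau)}(d)V_0^{1/N}+\sigma^{(\tau)}(d)V_1^{1/N}\big]d\omega. \tag{3}$$

**One-dimensional comparison.** For a needle, put
$$\tilde f_s(t)=f(s)\cos_\kappa(t-s)+f'(s)\sin_\kappa(t-s).$$
Sturm comparison gives $\ell\le\pi_\kappa$ and $f\le\tilde f_s$ on $(0,\ell)$ for $0<s<\ell$. Consequently
$$h(s+r)\le h(s)J_{h'(s)/h(s)}(r)\qquad(r>0). \tag{4}$$
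The inequality $\tilde f_s(0)\ge0$ gives $h'(s)/h(s)\le C_s:=n(s^{-1}+\sqrt{|\kappa|})$. Hence
$$h(t)\le e^{C_s(t-s)}h(s)\qquad(0<s\le t). \tag{5}$$

**Two marginal theorems.** Let μ, ν be finite measures on Polish spaces $Y,Z$.

*Strassen* [St, Theorem 11]. Let $\mathcal R\subset Y\times Z$ be closed, and suppose
$$\nu(F)\le C\mu(\mathcal R^{-1}F)\quad\text{for all compact }F\subset Z. \tag{6}$$
Then some measure on $\mathcal R$ has second marginal ν and first marginal at most $C\mu$. To reduce to the usual case of equal masses, add to $Z$ a point related to all of $Y$.

*Kellerer* ([Kel]; see [BGMS, Proposition 2.1]). Suppose a Borel set $M\subset Y\times Z$ carries no nonzero measure with marginals at most μ and ν. Then $M\subset(N_1\times Z)\cup(Y\times N_2)$ for Borel sets with $\mu(N_1)=\nu(N_2)=0$.

We call $y$ a *τ-intermediate point* of $(x,z)$ if $d(x,y)=\tau d(x,z)$ and $d(y,z)=(1-\tau)d(x,z)$.

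**Lemma 4.** Let $g:X\to\mathbb R$ be 1-Lipschitz. Let $\phi_0<\phi_1$ be continuous, strictly increasing functions on a compact set $T\subset\mathbb R$. Put $\theta=\phi_1-\phi_0$ and
$$G=\{(x,z):\ g(x)=\phi_0(t),\ g(z)=\phi_1(t),\ d(x,z)=\theta(t)\text{ for some }t\in T\}.$$
Let $\mu_i\le m/V_i$ be boundedly supported probabilities, concentrated on Borel sets $D_i$, that have a coupling concentrated on $G$. If a Borel set $W$ contains all τ-intermediate points of all pairs in $G\cap(D_0\times D_1)$, then
$$m(W)^{1/N}\ge\inf_{t\in T}\big[\sigma^{(1-\tau)}(\theta(t))V_0^{1/N}+\sigma^{(\tau)}(\theta(t))V_1^{1/N}\big].$$

*Proof.* The map $(g,g)$ sends the given coupling to the monotone coupling of $g_\#\mu_0$ and $g_\#\mu_1$. This is their unique optimal coupling for the quadratic cost. So every optimal coupling π of $\mu_0,\mu_1$ satisfies
$$W_2^2(g_\#\mu_0,g_\#\mu_1)\le\int|g(z)-g(x)|^2d\pi\le\int d^2\,d\pi\le W_2^2(g_\#\mu_0,g_\#\mu_1).$$
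Equality and uniqueness show that π is concentrated on $G$. Hence $\mu_\tau(W)=1$ for every geodesic from $\mu_0$ to $\mu_1$. Now apply (3). ∎

**Lemma 5.** For compact $F\subset U_R$ and $0<\tau<1$, the compact set
$$F^\tau=\{x:\ u(x)=\tau u(y),\ d(x,y)=(1-\tau)u(y)\text{ for some }y\in F\}$$
satisfies $m(F^\tau)\ge c_R\tau^Nm(F)$, where $c_R>0$ depends only on $K,N,R$. Moreover, $u_\#(m|_U)\ll\mathcal L^1$.

*Proof.* Choose $c_R$ with $\sigma^{(\tau)}(\theta)^N\ge c_R\tau^N$ for $\theta\le R$. Let $C\subset B_R(p)$ be compact, and let $Z(p,C)$ be the set of τ-intermediate points of pairs in $\{p\}\times C$. Apply (3) to the normalized restrictions of $m$ to $\bar B_r(p)$ and $C$, and let $r\downarrow0$. The compact sets of intermediate points decrease to $Z(p,C)$, so
$$m(Z(p,C))\ge c_R\tau^Nm(C).$$

Let $(p_i)$ be dense in Ω and put $u_k=\min_{i\le k}d(\cdot,p_i)$. Then $u_k\to u$ uniformly on $F$. For large $k$, partition $F$ into sets $F_1,\dots,F_k$ according to the least index attaining this minimum. Take compact sets $C_i\subset F_i$.

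The sets $Z(p_i,C_i)$ are disjoint. Indeed, suppose $x$ is intermediate for $(p_i,y)$ and $(p_j,y')$, where $y\in F_i$, $y'\in F_j$ and $i<j$. Since $p_i$ is nearest to $y$, we have $d(x,p_i)\le d(x,p_j)$. Hence $d(y',p_i)\le d(y',p_j)$, contradicting $y'\in F_j$.

By inner regularity, the compact set
$$\{x:\ u(x)\le\tau u_k(y),\ d(x,y)=(1-\tau)u_k(y)\text{ for some }y\in F\}$$
therefore has measure at least $c_R\tau^Nm(F)$. For large $k$ it lies in any prescribed neighbourhood of $F^\tau$. This proves the estimate.

Suppose $T\subset(0,R)$ is compact and Lebesgue-null, with $m(u^{-1}T)>0$. The estimate gives $m(u^{-1}(\tau T))>0$ for every τ. But Fubini's theorem gives $\int_0^1m(u^{-1}(\tau T))\,d\tau=0$, a contradiction. ∎

We can thus write $m|_U=\int_0^\infty m_t\,dt$, where $(m_t)$ is a Borel family of finite measures and $m_t$ is concentrated on $\{u=t\}$.

## 3. Balanced contractions

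**Lemma 6.** Let $Y,Z,\mu,\nu,\mathcal R$ be as in Strassen's theorem, and assume (6).

(i) There are Borel functions $a:Y\to[0,\infty]$ and $b:Z\to[0,\infty]$, and a measure π on $\mathcal R$ with marginals $a\mu$ and ν, such that
$$b(y)\le a(x)\ \text{ for all }(x,y)\in\mathcal R,\qquad b(y)=a(x)>0\ \text{ for π-a.e. }(x,y).$$

(ii) For any such $a,b,\pi$ and any constant $C$ satisfying (6), we have $a\le C$ μ-a.e.

*Proof.* (i) Minimize $\int a^2d\mu$ over measures on $\mathcal R$ with marginals $a\mu$ and ν. Strassen's theorem gives a competitor with bounded $a$. Along a subsequence of a minimizing sequence, the densities converge weakly in $L^2(\mu)$, so the measures are tight. Since $\mathcal R$ is closed, a minimizer π exists. Let $b(y)$ be the conditional mean of $a(x)$ given $y$ under π.

Let $\tilde\pi$ be a measure on $\mathcal R$ with first marginal at most μ and second marginal $\chi\nu$, where $\chi\le1$. For $0\le\eta\le1$, the measure $(1-\eta\chi(y))\pi+\eta\tilde\pi$ is a competitor. Differentiating at $\eta=0$ gives
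$$\int a(x)\,d\tilde\pi\ge\int a(x)\chi(y)\,d\pi=\int b(y)\,d\tilde\pi .$$
So $\mathcal R\cap\{a(x)<b(y)\}$ carries no nonzero such $\tilde\pi$. Take $N_1,N_2$ from Kellerer's theorem, and redefine $a=\infty$ on $N_1$ and $b=0$ on $N_2$. Then $b(y)\le a(x)$ everywhere on $\mathcal R$.

Both sides have the same finite π-integral, so they agree π-a.e. Finally, $a(x)>0$ π-a.e. because the first marginal is $a\mu$.

(ii) We have $\mathcal R^{-1}\{b>C\}\subset\{a>C\}$. By inner regularity,
$$\int_{\{a>C\}}a\,d\mu=\nu(\{b>C\})\le C\mu(\{a>C\}).$$
Hence $\mu(\{a>C\})=0$. ∎

**Proposition 7.** There are jointly Borel $[0,\infty]$-valued functions $a_\varepsilon(x)$, for $x\in U$, and $b_\varepsilon(y)$, for $u(y)>\varepsilon$, such that
$$b_\varepsilon(y)\le a_\varepsilon(x)\quad\text{for all }\varepsilon>0\text{ and all }(x,y)\in\Gamma_\varepsilon. \tag{7}$$
There is also a Borel family of measures $\pi_{s,\varepsilon}$ such that almost every $(s,\varepsilon)\in(0,\infty)^2$ is *good*, in the following sense:

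- $\pi_{s,\varepsilon}$ is concentrated on $\Gamma_\varepsilon\cap\{a_\varepsilon(x)=b_\varepsilon(y)>0\}$;
- its marginals are $a_\varepsilon m_s$ and $m_{s+\varepsilon}$;
- $a_\varepsilon\le C(s,\varepsilon)$ $m_s$-a.e., where $C$ is a fixed locally bounded function.

*Proof.* For a compact rectangle $P\subset(0,\infty)^2$, put
$$Y=\{(x,\varepsilon):(u(x),\varepsilon)\in P\},\qquad Z=\{(y,\varepsilon):(u(y)-\varepsilon,\varepsilon)\in P\}.$$
Give both spaces the finite measure $m\otimes\mathcal L^1$, written $|\cdot|$. Relate $(x,\varepsilon)$ to $(y,\varepsilon)$ when $(x,y)\in\Gamma_\varepsilon$. This relation $\mathcal R$ is closed and preserves the parameter in $P$.

To check (6), let $F\subset Z$ be compact and $E=\mathcal R^{-1}F$. Consider the slices
$$F(\tau)=\{y:(y,(1-\tau)u(y))\in F\},\qquad E(\tau)=\{x:(x,(\tau^{-1}-1)u(x))\in E\}.$$
Then $F(\tau)^\tau\subset E(\tau)$, and a change of variables gives
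$$|F|=\int_0^1\!\!\int_{F(\tau)}u\,dm\,d\tau,\qquad|E|=\int_0^1\tau^{-2}\!\int_{E(\tau)}u\,dm\,d\tau .$$
On nonempty slices, τ and $u$ lie between positive constants depending only on $P$. Lemma 5 therefore gives $|F|\le C_P|E|$, and Lemma 6 applies.

Tile $(0,\infty)^2$ by the rectangles $[2^i,2^{i+1})\times[2^j,2^{j+1})$. Apply Lemma 6 on each closure, restrict to the tile, and combine the results. Then disintegrate the resulting measure over $(s,\varepsilon)=(u(x),\varepsilon)$, with respect to $ds\,d\varepsilon$. Uniqueness of disintegration identifies the marginals. ∎

For almost every ε, the pair $(s,\varepsilon)$ is good for almost every $s$. For such ε, the measure $\pi_\varepsilon=\int\pi_{s,\varepsilon}\,ds$ is an ε-contraction with Jacobian $a_\varepsilon$.

Let $\tilde\pi$ be any other ε-contraction, with Jacobian $\tilde a$. Let $\Phi\ge0$ be convex and $C^1$, and let $I\subset(0,\infty)$ be a compact interval. Restrict both contractions to $\{u(x)\in I\}$. There $a_\varepsilon(x)$ and $b_\varepsilon(y)$ are essentially bounded, and the second marginals agree. By convexity and (7),
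$$\int_{u^{-1}(I)}\big[\Phi(\tilde a)-\Phi(a_\varepsilon)\big]dm\ \ge\int\Phi'(a_\varepsilon(x))\,d(\tilde\pi-\pi_\varepsilon)\ \ge\int\Phi'(b_\varepsilon(y))\,d(\tilde\pi-\pi_\varepsilon)=0. \tag{8}$$
In particular, $\pi_\varepsilon$ is balanced.

Put $\varepsilon_0=\min(1,\pi_{K/N}/4)$ and
$$c(\varepsilon)=(\cos_{K/N}\varepsilon)^{N/n}=1-\tfrac12\kappa\varepsilon^2+O(\varepsilon^4).$$

**Proposition 8 (discrete Riccati inequality).** For almost every $\varepsilon\in(0,\varepsilon_0)$,
$$a_\varepsilon^{1/n}+b_\varepsilon^{-1/n}\le2c(\varepsilon)\qquad m\text{-a.e. on }\{u>\varepsilon,\ a_\varepsilon>0\}. \tag{9}$$

*Proof.* Suppose not. We have $a_\varepsilon<\infty$ and $0<b_\varepsilon<\infty$ almost everywhere. By a countable covering, there are $a_*,b_*\in(0,\infty)$ and an interval $I\subset(0,\varepsilon_0)$ with
$$S:=\tfrac12\big(a_*^{1/n}+b_*^{-1/n}\big)>\bar c:=\sup_Ic,$$
such that the set
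$$E=\{(y,\varepsilon):\ \varepsilon\in I,\ u(y)>\varepsilon,\ a_\varepsilon(y)\ge a_*,\ b_\varepsilon(y)\le b_*\}$$
has positive $m\otimes\mathcal L^1$ measure. Define $\beta\in(-1,1)$ by
$$1+\beta=a_*^{1/n}/S,\qquad1-\beta=b_*^{-1/n}/S.$$

*Choice of levels.* Consider the pairs $(t,\varepsilon)$ for which $m_t(\{y:(y,\varepsilon)\in E\})>0$ and both $(t-\varepsilon,\varepsilon)$ and $(t,\varepsilon)$ are good. They form a set of positive planar measure. By Fubini's theorem, this set contains $\{(t,e(t)):t\in T\}$ for some affine function $e$ of slope β and some compact set $T$ of positive length. Put
$$\phi_0(t)=t-e(t),\qquad\phi_1(t)=t+e(t),$$
$$W=\{y:\ u(y)\in T,\ (y,e(u(y)))\in E\}.$$
Both $\phi_i$ are strictly increasing, and $0<m(W)<\infty$.

*The two measures.* Let $W'\subset W$ be a bounded Borel set of positive measure. The measures
$$\int_T1_{W'}(y)\,\pi_{t-e(t),e(t)}(dx,dy)\,dt,\qquad\int_T\frac{1_{W'}(y)}{a_{e(t)}(y)}\,\pi_{t,e(t)}(dy,dz)\,dt$$
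both have $y$-marginal $m|_{W'}$. Glue them and normalize. Let $\mu_0$ and $\mu_1$ be the laws of $x$ and $z$. Almost surely, with $t=u(y)$,
$$u(x)=\phi_0(t),\quad u(z)=\phi_1(t),\quad d(x,z)=2e(t),$$
$$a_{e(t)}(x)=b_{e(t)}(y)\le b_*,\qquad b_{e(t)}(z)=a_{e(t)}(y)\ge a_* .$$
Thus $\mu_0$ and $\mu_1$ are concentrated, respectively, on
$$D_0=\bigcup_{t\in T}\{u=\phi_0(t),\ a_{e(t)}\le b_*\},\qquad D_1=\bigcup_{t\in T}\{u=\phi_1(t),\ b_{e(t)}\ge a_*\}.$$
These sets are Borel because $t$ is determined by the value of $u$. Moreover,
$$m(W')\mu_0\le b_*\int_Tm_{\phi_0(t)}\,dt\le\frac{b_*}{1-\beta}\,m,$$
$$m(W')\mu_1\le\frac1{a_*}\int_Tm_{\phi_1(t)}\,dt\le\frac1{a_*(1+\beta)}\,m.$$

*Every midpoint lies in $W$.* Let $x\in D_0$ and $z\in D_1$ have the same parameter $t$, with $d(x,z)=2e(t)$. Let $y$ be any midpoint. Then $u(y)=t$, and both $(x,y)$ and $(y,z)$ lie in $\Gamma_{e(t)}$. By (7),
$$b_{e(t)}(y)\le a_{e(t)}(x)\le b_*,\qquad a_{e(t)}(y)\ge b_{e(t)}(z)\ge a_* .$$
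Hence $y\in W$.

*Conclusion.* We have $\sigma^{(1/2)}(2\varepsilon)=\frac12c(\varepsilon)^{-n/N}$. Lemma 4, with $g=u$, gives
$$\Big(\frac{m(W)}{m(W')}\Big)^{1/N}\ge\frac{\big((1-\beta)/b_*\big)^{1/N}+\big((1+\beta)a_*\big)^{1/N}}{2\bar c^{\,n/N}}=\Big(\frac S{\bar c}\Big)^{n/N}>1 .$$
Letting $W'\uparrow W$ gives a contradiction. ∎

## 4. Proof of Theorem 1

Let $\mathcal E$ be the set of $\varepsilon\in(0,\varepsilon_0)$ for which (9) holds and $(s,\varepsilon)$ is good for a.e. $s$. Put $\mathsf H_\varepsilon=(a_\varepsilon-1)/\varepsilon$. Fix a continuous $w:[0,\infty)\to(0,\infty)$ such that $\bar m=w(u)\,m|_U$ is a probability measure.

### Step 1. Discrete needles

An *ε-needle* is a probability measure
$$\nu=\varepsilon\sum_kw(t_k)h_k\delta_{x_k},\qquad t_k=u(x_k),\quad h_k>0,$$
on a finite or infinite sequence $x_0,x_1,\dots$ with these properties:

- $0<t_0\le\varepsilon$, and consecutive points form pairs in $\Gamma_\varepsilon$;
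- $h_{k+1}=a_\varepsilon(x_k)h_k$ whenever $x_{k+1}$ exists;
- at every interior index, the numbers $f_k=h_k^{1/n}$ satisfy
$$f_{k-1}+f_{k+1}\le2c(\varepsilon)f_k. \tag{10}$$

We claim that, for $\varepsilon\in\mathcal E$, the measure $\bar m$ is an average of ε-needles.

Disintegrate $\pi_\varepsilon=a_\varepsilon(x)\,m(dx)\,p(x,dy)$. Run the Markov chain with kernel $p$ and finite initial measure $m|_{\{0<u\le\varepsilon\}}$. Stop it at the first point where $a_\varepsilon=0$. Let $\mathbb P$ be the measure on paths. Put $g_k=\prod_{i<k}a_\varepsilon(x_i)$, with $g_k=0$ after stopping. The marginal identities for $\pi_\varepsilon$ give, by induction,
$$\int g_k\varphi(x_k)\,d\mathbb P=\int_{\{k\varepsilon<u\le(k+1)\varepsilon\}}\varphi\,dm\qquad(\varphi\ge0\text{ Borel}).$$

In particular, almost every path avoids any given $m$-null set. So almost surely its consecutive points lie in $\Gamma_\varepsilon$ and satisfy $b_\varepsilon(x_k)=a_\varepsilon(x_{k-1})<\infty$. By (9), the numbers $g_k^{1/n}$ satisfy (10).

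The function $\zeta=\sum_kw(t_k)g_k$ has $\int\zeta\,d\mathbb P=1$. Put $h_k=g_k/(\varepsilon\zeta)$, and let $q_\varepsilon\in\mathcal P(\mathcal P(U))$ be the law of the resulting ε-needle under $\zeta\,\mathbb P$. Then $\int\nu\,dq_\varepsilon(\nu)=\bar m$, as claimed.

The family $(q_\varepsilon)$ is tight. Indeed, given $\eta>0$, choose compact sets $K_i\subset U$, $i\ge1$, with $\bar m(U\setminus K_i)\le4^{-i}\eta$. The set $\{\nu:\nu(U\setminus K_i)\le2^{-i}\text{ for all }i\}$ is compact. By Markov's inequality, it has $q_\varepsilon$-measure at least $1-\eta$.

### Step 2. Limits of discrete needles

**Lemma 9.** Let $\varepsilon_j\to0$, and let $\nu_j$ be $\varepsilon_j$-needles converging weakly to $\nu\in\mathcal P(U)$. Then $\nu=\gamma_\#(wh\,dt)$ for a unique needle $(\gamma,h)$, and
$$(\mathrm{id},\mathsf H_{\varepsilon_j})_\#\nu_j\to(\gamma,h'/h)_\#(wh\,dt)\quad\text{weakly on }U\times\mathbb R .$$

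*Proof.* A needle is determined by its measure, so it suffices to argue along subsequences. Assume that the suprema of the nodes $t_k$ converge to $\ell\in[0,\infty]$. Since $\nu(\{u>\ell\})=0$, we have $\ell>0$.

Choose $\lambda>0$ with $c(\varepsilon)\le\cosh\lambda\varepsilon$ for small ε. By (10) and the discrete maximum principle, for $i<k<l$,
$$f_k\ge\frac{\sinh\lambda(t_l-t_k)}{\sinh\lambda(t_l-t_i)}f_i+\frac{\sinh\lambda(t_k-t_i)}{\sinh\lambda(t_l-t_i)}f_l. \tag{11}$$

Fix $R$, and let $M_j$ be the largest $f_k$ with $t_k\le R$. For large $j$, these nodes span an interval of length at least $\frac12\min(\ell,R)$. Apply (11) between a maximum point and the farther end of that interval. It gives $f_k\ge M_j/(2\cosh\lambda R)$ on a subinterval of length at least $\frac18\min(\ell,R)$. Since $\nu_j$ has mass one, the $M_j$ are bounded.

By (10), the sequence $f_k-Ct_k^2$ is then concave on $(0,R]$, with $C$ independent of $j$. Compactness of bounded concave functions and a diagonal argument give a subsequence along which the piecewise linear interpolants of $f_k$ converge locally uniformly on $(0,\ell)$ to some $f\ge0$. Their slopes converge to $f'$ almost everywhere. Summing (10) by parts against a nonnegative test function gives $f''+\kappa f\le0$. By (11), $f$ is either positive on $(0,\ell)$ or identically zero.

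Join a nearest point of Ω to $x_0$, and then join consecutive points $x_k$, by geodesics. This gives a unit-speed geodesic $\gamma_j$ with $u(\gamma_j(t))=t$. By tightness, the $\gamma_j$ meet a fixed compact set. A subsequence therefore converges locally uniformly on $[0,\ell)$ to a geodesic γ with $u(\gamma(t))=t$.

Put $h=f^n$. Bounded convergence of the Riemann sums, tested against $C_c(U)$, gives $\nu=\gamma_\#(wh\,dt)$. In particular $f>0$. For almost every $t\in(0,\ell)$, with $k=k(j)$ chosen so that $t_k\le t<t_{k+1}$,
$$\mathsf H_{\varepsilon_j}(x_k)=\frac{(f_{k+1}/f_k)^n-1}{\varepsilon_j}\longrightarrow\frac{h'(t)}{h(t)} .$$
Bounded convergence now gives the last assertion against $C_c(U\times\mathbb R)$. The limit is a probability measure, so the convergence is weak. ∎

Take any sequence in $\mathcal E$ tending to zero, and pass to a subsequence with $q_{\varepsilon_j}\to q$. Every $\nu\in Q:=\operatorname{supp}q$ is a limit of $\varepsilon_j$-needles, so it is the measure of a needle. This family of needles is measurable, because
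$$\varphi(\gamma(t))w(t)h(t)=\lim_{k\to\infty}k\int_{\{t<u<t+1/k\}}\varphi\,d\nu\qquad(\varphi\in C_b(U)).$$
Also $\int\nu\,dq=\bar m$. Dividing by $w(u)$, we obtain a needle decomposition.

### Step 3. Identification of the mean curvature

For any needle decomposition, write
$$\hat m=h_\alpha(t)\,dt\,dq(\alpha),\qquad\xi(\alpha,t)=\gamma_\alpha(t),\qquad L(\alpha,t)=h_\alpha'(t)/h_\alpha(t).$$
Then $\xi_\#\hat m=m|_U$. Let $\mathbb E[\,\cdot\mid\xi]$ denote the conditional mean under $\hat m$, viewed as a function on $U$. Fix a compact interval $I\subset(0,\infty)$, and put $\mathcal S(\varphi)=\int_{u^{-1}(I)}e^\varphi\,dm$.

Sliding mass along the needles gives an ε-contraction with Jacobian $1+\varepsilon\,\mathbb E[L_\varepsilon\mid\xi]$, where
$$L_\varepsilon=\frac{h_\alpha(t+\varepsilon)-h_\alpha(t)}{\varepsilon h_\alpha(t)} .$$
By (8) with $\Phi(a)=e^{(a-1)/\varepsilon}$, we have $\mathcal S(\mathsf H_\varepsilon)\le\mathcal S(\mathbb E[L_\varepsilon\mid\xi])$. The functions $L_\varepsilon$ converge to $L$, and by (5) they are uniformly bounded above for $t\in I$. Two applications of the reverse Fatou lemma give, for **every** needle decomposition,
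$$\limsup_{\mathcal E\ni\varepsilon\to0}\mathcal S(\mathsf H_\varepsilon)\le\mathcal S(\mathbb E[L\mid\xi])<\infty. \tag{12}$$
The conditional mean is allowed to equal $-\infty$ here.

For the decomposition obtained in Step 2, Lemma 9 and Skorokhod's representation theorem give
$$(\mathrm{id},\mathsf H_{\varepsilon_j})_\#\bar m\to(\xi,L)_\#(w\hat m). \tag{13}$$
Level sets of $u$ in $U$ are null, so lower semicontinuity yields
$$\int_{\{t\in I\}}e^L\,d\hat m\le\liminf_j\mathcal S(\mathsf H_{\varepsilon_j}). \tag{14}$$
Together, (12) and (14) force equality in the conditional Jensen inequality for the strictly convex exponential. Since $I$ is arbitrary, $L=\mathsf H\circ\xi$ almost everywhere for some finite function $\mathsf H$.

Suppose another sequence gives a function $\tilde{\mathsf H}$. The equal mixture of the two decompositions has $\mathbb E[L\mid\xi]=\frac12(\mathsf H+\tilde{\mathsf H})$. By (12) and (14),
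$$\max\{\mathcal S(\mathsf H),\mathcal S(\tilde{\mathsf H})\}\le\mathcal S\big(\tfrac12(\mathsf H+\tilde{\mathsf H})\big).$$
Strict convexity gives $\mathsf H=\tilde{\mathsf H}$.

By (13), therefore, $(\mathrm{id},\mathsf H_\varepsilon)_\#\bar m\to(\mathrm{id},\mathsf H)_\#\bar m$ as $\varepsilon\to0$ in $\mathcal E$. This implies convergence in measure: test against $(x,y)\mapsto\min(1,|y-\varphi(x)|)$, where φ is continuous and close to $\mathsf H$ in $\bar m$-measure. Theorem 1 follows. ∎

## 5. Proof of Theorem 2

Fix a decomposition as in Theorem 1(b). For each needle and $0<s<\min(\ell,R)$, put
$$\psi(s)=h(s)\,j_{h'(s)/h(s)}(R-s)=\int_s^{\min(R,\pi_\kappa)}\tilde f_s(t)_+^n\,dt,$$
and put $\psi(s)=0$ for larger $s$. When $\kappa>0$, the second equality uses $\tilde f_s(t)=-\tilde f_s(t-\pi_\kappa)\le0$ for $\pi_\kappa\le t\le\pi_\kappa+s$.

For $s<t<\pi_\kappa$ we have, in distributions,
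$$\partial_s\tilde f_s(t)=(f''+\kappa f)(s)\,\sin_\kappa(t-s)\le0 .$$
So ψ is nonincreasing. Monotone convergence and (4) give
$$\psi(0+)=\int_0^{\min(R,\pi_\kappa)}\big(f(0)\cos_\kappa t+f'(0)\sin_\kappa t\big)_+^n\,dt\ \ge\int_0^Rh\,dt .$$
Integrating in $q$, separately over $\{f(0)>0\}$ and $\{f(0)=0\}$, proves (1).

The expression under the limit in (2) equals $\delta^{-1}\int_0^\delta\int\psi_\alpha(s)\,dq\,ds$. By monotone convergence it tends to $\int\psi_\alpha(0+)\,dq$, which is the right side of (1).

Suppose this integral is finite. Then Σ gives no mass to $\{H=\infty\}$. Let $\varphi\in C_c(X\times\mathbb R)$ vanish for $H<-M$. For $s<\min(\ell,R/2)$,
$$\big|\varphi\big(\gamma(s),h'(s)/h(s)\big)\big|\,h(s)\le\frac{\|\varphi\|_\infty}{j_{-M}(R/2)}\,\psi(0+).$$
Dominated convergence gives the stated convergence to Σ. Thus Σ is determined by $\mathsf H$, and then (2) determines Θ. ∎

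**Recovering Ketterer's theorem.** Assume the hypotheses of [K1, Theorem 1.1], and replace Ω by its closure. The Cavalletti–Mondino decomposition used there, restricted to $U$, is a needle decomposition whose needles are disjoint in $U$.

Almost every $y$ with $u(y)>\varepsilon$ is a non-branching point, so exactly one $x$ satisfies $(x,y)\in\Gamma_\varepsilon$. There is therefore only one ε-contraction, and its Jacobian at $\gamma_\alpha(t)$ is $h_\alpha(t+\varepsilon)/h_\alpha(t)$. Hence this decomposition satisfies Theorem 1(b).

Finite outer curvature gives $h_\alpha(0)>0$ for almost every α. Thus $\Theta=0$ and $\Sigma=(\mathrm{id},H^+)_\#m_S$, in the notation of [K1], and (1) gives Ketterer's one-sided inequality. Adding the inequalities for $\overline\Omega$ and $\overline{X\setminus\Omega}$ gives his two-sided inequality.

## 6. Proof of Theorem 3

Now $X$ is compact and $m(X)=1$. For a nonempty closed set $A\ne X$, fix a decomposition from Theorem 1 with $\Omega=A$. For every $t>0$, define
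$$m_t^A=\int\delta_{\gamma_\alpha(t)}\,h_\alpha(t)\,dq^A(\alpha).$$
These measures are finite by (5), and they form a version of the level measures of $d_A$.

If compact sets $F_\delta$ decrease to $F$ as $\delta\downarrow0$, then for every $s>0$,
$$\limsup_{\delta\downarrow0}\delta^{-1}m\big(F_\delta\cap\{s\le d_A\le s+\delta\}\big)\le m_s^A(F). \tag{15}$$
Indeed, the inequality holds on each needle, and (5) supplies the domination for the reverse Fatou lemma.

### 6.1 A mean curvature bound

**Proposition 10.** Let $\varepsilon,\lambda>0$. Let $A,B$ be nonempty compact sets with $B=\{d_A\ge\varepsilon\}$ and $A=\{d_B\ge\varepsilon\}$. Suppose
$$m_\varepsilon^A(F)\le\lambda\,m^B_\varepsilon(\{d_F\le\varepsilon\})\quad\text{for all compact }F\subset\{d_A=\varepsilon\}. \tag{16}$$
Then, with $H=\varepsilon^{-1}\log\lambda+|K|\varepsilon$,
$$m^A_\varepsilon(X)\le e^{|K|\varepsilon^2}\max(1,\lambda)\,\frac{1-m(A)-m(B)}\varepsilon, \tag{17}$$
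$$m(B)\le m_\varepsilon^A(X)\,j_H(\max d_A-\varepsilon). \tag{18}$$

*Proof.* The continuous function $g=d_A-(d_B-\varepsilon)_+$ equals $d_A$ off $A$ and $\varepsilon-d_B$ on $A$. It is 1-Lipschitz because $X$ is geodesic. For compact $F\subset\{g=t\}$ and $0\le s<t$, put
$$P_sF=\{g=s,\ d_F=t-s\}.$$
The right side of (16) is $\lambda m_\varepsilon^B(P_0F)$.

*Step 1: an interpolation estimate.* Let $0<s<t$ and $\Lambda>0$. Suppose $m_t^A(F)\le\Lambda m_\varepsilon^B(P_0F)$ for all compact $F\subset\{g=t\}$. We claim that, for all such $F$,
$$m_t^A(F)\le\big(e^{|K|t^2}\Lambda\big)^{1-s/t}\,m_s^A(P_sF). \tag{19}$$

We may assume $m_t^A(F)>0$. Strassen's theorem couples a measure at most $\Lambda m_\varepsilon^B$ with $m_t^A|_F$, along pairs at distance $t$. By disintegration, lift this coupling to a measure Π on pairs $(\beta,\alpha)$ of a $B$-needle and an $A$-needle. Its mass is $m_t^A(F)$, and its marginals are at most $\Lambda h_\beta(\varepsilon)q^B$ and $h_\alpha(t)q^A$. Almost everywhere,
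$$\gamma_\alpha(t)\in F,\qquad d(\gamma_\beta(\varepsilon),\gamma_\alpha(t))=t.$$

Fix $\eta\in(0,1)$. Restrict Π to the pairs for which $h_\beta\ge\eta h_\beta(\varepsilon)$ on $[\varepsilon,\varepsilon+\delta]$ and $h_\alpha\ge\eta h_\alpha(t)$ on $[t,t+\delta]$. The mass $M_\delta$ of this restriction tends to $m_t^A(F)$ as $\delta\downarrow0$.

Choose $(\beta,\alpha)$ from the normalized restriction, and independently choose $r$ uniformly in $[0,\delta]$. Put
$$x=\gamma_\beta(\varepsilon+\delta-r),\qquad z=\gamma_\alpha(t+r).$$
Then $g(x)=r-\delta$, $g(z)=t+r$, $d(x,z)=t+\delta$ and $d_F(z)\le\delta$. The laws of $x$ and $z$ are at most $m/V_0$ and $m/V_1$, where $V_1=\eta\delta M_\delta$ and $V_0=V_1/\Lambda$.

Apply Lemma 4 with $T=[0,\delta]$, $D_0=X$, $D_1=\{d_F\le\delta\}$, $\tau=(s+\delta)/(t+\delta)$ and
$$W_\delta=\{s\le g\le s+\delta,\ d_F\le t-s+\delta\}.$$
We have $\sigma^{(\tau)}(\theta)\ge\tau e^{-|K|\theta^2(1-\tau)/(2N)}$. For $K\ge0$ this follows from $\sigma^{(\tau)}\ge\tau$, and for $K<0$ from $\coth y-1/y\le y/3$. The arithmetic–geometric mean inequality now gives
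$$m(W_\delta)\ge e^{-|K|(t+\delta)^2\tau(1-\tau)}\Lambda^{-(1-\tau)}\eta\delta M_\delta .$$
Divide by δ, let $\delta\downarrow0$ using (15), and then let $\eta\uparrow1$. This proves (19).

*Step 2: proof of (17).* Use (19) with $t=\varepsilon$, $\Lambda=\lambda$ and $F=\{g=\varepsilon\}$, and integrate over $s\in(0,\varepsilon)$.

*Step 3: proof of (18).* For $\varepsilon\le s<t$, let $\Lambda(s,t)$ be the least nonnegative constant such that
$$m_t^A(F)\le\Lambda(s,t)\,m_s^A(P_sF)\quad\text{for all compact }F\subset\{g=t\}.$$
By (5), $\Lambda(s,t)\le e^{C_s(t-s)}$. Put $\lambda_s=\lambda e^{C_\varepsilon(s-\varepsilon)}$.

Let $\varepsilon<s<t$ and suppose $\Lambda(s,t)>0$. Since $P_0P_\varepsilon P_sF\subset P_0F$, the hypothesis of Step 1 holds with $\Lambda=\lambda_s\Lambda(s,t)$. Hence
$$\Lambda(s,t)\le\big(e^{|K|t^2}\lambda_s\Lambda(s,t)\big)^{1-s/t}.$$
It follows that
$$\Lambda(s,t)\le\big(e^{|K|t^2}\lambda_s\big)^{(t-s)/s},$$
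which is also true when $\Lambda(s,t)=0$.

Let $a_\rho$ be the balanced Jacobians for $\Omega=A$. Lemma 6(ii), applied to $\pi_{s,\rho}$, gives $a_\rho\le\Lambda(s,s+\rho)$ $m_s^A$-a.e., for almost every $(s,\rho)$ with $s>\varepsilon$. Let $\rho\to0$ along a sequence in $\mathcal E$ for which this holds for a.e. $s$. Theorem 1 shows that, on almost every needle,
$$\frac{h'(s)}{h(s)}\le\frac{\log\lambda_s}s+|K|s\quad\text{for a.e. }s\in(\varepsilon,\ell).$$
The right derivative $h'$ is right-continuous, so $h'(\varepsilon)/h(\varepsilon)\le H$ whenever $\ell>\varepsilon$. Integrating (4) from level ε gives (18). ∎

### 6.2 The variational problem

Let $v=m(E)$, and assume $p=m^+(E)<\infty$. Then $m(\bar E)=v$. Below, ε tends to zero along a sequence realizing the lower limit $p$.

Fix $k>0$ with $\sqrt{p/k}<\min(v,1-v)$. For $\varepsilon<1/(4k)$, minimize
$$\mathcal F(A,B)=1-m(A)-m(B)+\varepsilon k\,(m(A)-v)^2$$
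over pairs of compact sets, possibly empty, with $d(A,B)\ge\varepsilon$.

The functional is continuous and decreasing in each of $m(A)$ and $m(B)$. Measure is upper semicontinuous under Hausdorff convergence, so a minimizer exists. Replace $B$ by $\{d_A\ge\varepsilon\}$, and then $A$ by $\{d_B\ge\varepsilon\}$. The new pair is still a minimizer, and it satisfies both identities in Proposition 10.

Comparison with $(\bar E,\{d_E\ge\varepsilon\})$ gives
$$\frac{1-m(A)-m(B)}\varepsilon+k(m(A)-v)^2\le p+o(1). \tag{20}$$
In particular, $A$ and $B$ are nonempty for small ε. Put $\lambda=1-2\varepsilon k(m(A)-v)\in[\frac12,\frac32]$.

**First variation.** For a nonempty compact set $F\subset\{d_A=\varepsilon\}$, consider the admissible pair
$$A_\delta=A\cap\{d_F\ge\varepsilon+\delta\},\qquad B_\delta=B\cup\{d_F\le\delta\}.$$
Let $x_\delta=m(A\setminus A_\delta)$ and $y_\delta=m(B_\delta\setminus B)$. Minimality gives
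$$y_\delta\le\lambda x_\delta+\varepsilon kx_\delta^2.$$

Since $F\subset B$, the set $A\setminus A_\delta$ lies in $\{\varepsilon\le d_B\le\varepsilon+\delta,\ d_F\le\varepsilon+\delta\}$. By (15),
$$\limsup_{\delta\downarrow0}x_\delta/\delta\le m_\varepsilon^B(\{d_F\le\varepsilon\}).$$
If an $A$-needle has $\ell>\varepsilon$ and $\gamma(\varepsilon)\in F$, then $\gamma((\varepsilon-\delta,\varepsilon))\subset B_\delta\setminus B$. By Fatou's lemma,
$$\liminf_{\delta\downarrow0}y_\delta/\delta\ge m^A_\varepsilon(F).$$
This proves (16).

Now exchange the roles of $A$ and $B$ in the variation. If $A$ gains mass $x_\delta$ and $B$ loses mass $y_\delta$, then $x_\delta\to0$ and minimality gives $\lambda x_\delta-\varepsilon kx_\delta^2\le y_\delta$. The same argument proves (16) for $(B,A,1/\lambda)$.

**Passing to the limit.** Put $H_\varepsilon=\varepsilon^{-1}\log\lambda$, so that $|H_\varepsilon|\le4k$. Put $r_\varepsilon=\max d_B-\varepsilon$. The 1-Lipschitz function $g$ of Proposition 10 has minimum $-r_\varepsilon$ and maximum $\max d_A$. Hence $\max d_A\le D-r_\varepsilon$.

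By (17) and (20), both $m_\varepsilon^A(X)$ and $m_\varepsilon^B(X)$ are at most $p+o(1)$. By (18),
$$m(A)\le(p+o(1))\,j_{-H_\varepsilon+|K|\varepsilon}(r_\varepsilon),\qquad m(B)\le(p+o(1))\,j_{H_\varepsilon+|K|\varepsilon}(D-r_\varepsilon).$$
Pass to a subsequence with $H_\varepsilon\to H$, $r_\varepsilon\to r$ and $m(A)\to v_k$. Then $|v_k-v|\le\sqrt{p/k}$, and
$$v_k\le p\,j_{-H}(r),\qquad1-v_k\le p\,j_H(D-r).$$
Consequently
$$p\ge\min\Big\{\frac{v_k}v,\frac{1-v_k}{1-v}\Big\}\,\mathcal I_{K,N,D}(v).$$
Letting $k\to\infty$ proves the first assertion of Theorem 3.

Finally, let $K>0$ and put $\mathcal J=V'\circ V^{-1}$. This function vanishes at 0 and 1, and it is concave because $V'$ is log-concave. Given $H\in\mathbb R$, choose $\theta\in(0,\pi_\kappa)$ with $H=n\cos_\kappa\theta/\sin_\kappa\theta$, and put $z=V(\theta)$. Then $j_{-H}\le z/\mathcal J(z)$ and $j_H\le(1-z)/\mathcal J(z)$. By concavity,
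$$\mathcal J(z)\max\Big\{\frac vz,\frac{1-v}{1-z}\Big\}\ge\mathcal J(v).$$
Thus $\mathcal I_{K,N,D}\ge\mathcal J$, which proves the second assertion. ∎
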